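\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}

\title{Free uniform spanning forests of powers of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $R$th power of a graph joins all pairs of vertices at distance at most $R$. We determine when the free uniform spanning forest is connected on high powers of a unimodular transitive graph. It is connected if the graph has at most quartic growth, and otherwise it has infinitely many trees. For a regular tree of degree at least $17$, the forest of the $R$th power is connected exactly when $R\le 2$. The main tool is an upper bound on a Fuglede--Kadison determinant, valid whenever the forest is connected.
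\end{abstract}

\maketitle

\section{Introduction}

We begin with a classical theorem.

\begin{theorem}[Pemantle \cite{Pem}]
The uniform spanning forest of $\Z^d$ is almost surely connected if $d\le 4$, and almost surely has infinitely many trees if $d\ge 5$.
\end{theorem}

On a general infinite graph there are two such forests. All our graphs are simple and locally finite, and \emph{transitive} means infinite, connected, and vertex-transitive. A transitive graph is \emph{unimodular} if its automorphism group is. Every Cayley graph is unimodular.

\begin{definition}
The free uniform spanning forest $\F(G)$ is the weak limit of the uniform spanning trees of finite connected subgraphs exhausting $G$. The wired forest is the limit obtained by identifying the vertices outside each subgraph to a point. If the edges have conductances, each tree is weighted by the product of its conductances.
\end{definition}

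Benjamini, Lyons, Peres, and Schramm \cite{BLPS} extended Pemantle's theorem to the wired forest of every transitive graph: it is connected exactly when the volume growth is at most quartic. The free forest behaves differently. It is connected on regular trees and on regular tessellations of the hyperbolic plane \cite{BLPS}, although these grow exponentially.

Pete and Tim\'ar \cite{PT} showed that the free forest is disconnected on certain products of a tree and a finite graph. They deduced that for some virtually free groups its connectivity depends on the generating set. They asked whether every finitely generated treeable group whose two forests differ has one Cayley graph with a disconnected free forest and another with a connected one. Bursics, Greb\'ik, and Vidny\'anszky \cite{BGV} recently proved this for free groups. They use generating sets built from long random words, together with the theorem that the free forest is a factor of i.i.d.

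These examples are specially constructed. We show that one may start with any unimodular transitive graph and simply increase the range of the edges. Write $G^R$ for the graph joining distinct vertices at distance at most $R$ in $G$.

\begin{theorem}\label{thm:main}
Let $G$ be a unimodular transitive graph. If its balls of radius $j$ have $O(j^4)$ vertices, then $\F(G^R)$ is almost surely connected for every $R$. Otherwise, for every sufficiently large $R$, the forest $\F(G^R)$ almost surely has infinitely many trees.
\end{theorem}

The new case is the one where the free and wired forests differ. A power of a Cayley graph is a Cayley graph, so the disconnected half of Pete and Tim\'ar's question has a positive answer, and every sufficiently large ball serves as the generating set. We do not address the connected half.

On trees of large degree we find the exact threshold.

\begin{theorem}\label{thm:tree}
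Let $\T_d$ be the $d$-regular tree, with $d\ge 17$. Almost surely, $\F(\T_d^R)$ is connected if $R\le 2$ and has infinitely many trees if $R\ge 3$.
\end{theorem}

The proofs compare a sum of squared determinants with a plain count of subsets. Kalai \cite{Kal} made this comparison for $\mathbb{Q}$-acyclic complexes, and Kahle and Newman \cite{KN} used it to prove that a determinantal $2$-tree has nonzero first homology with high probability. We apply it to a finite model of the forest, which is a random linear basis drawn from vectors of a lattice. The comparison forces the basis to generate a sublattice of exponentially large index. A connected forest, on the other hand, would give subexponential index.

Section \ref{sec:energy} sets up notation and states the determinant bound. We build the finite models in Section \ref{sec:models} and prove the bound in Section \ref{sec:count}. Theorem \ref{thm:main} is proved in Section \ref{sec:powers}. Section \ref{sec:trees} contains the proof of Theorem \ref{thm:tree} and an explicit bound for random walk conductances. Section \ref{sec:questions} lists some open questions.

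\section{Energy and determinants}\label{sec:energy}

Fix a unimodular transitive graph $G=(V,E)$ of degree $d$, and a vertex $o$. We will need to put conductances both on $G$ and on finite graphs that resemble it.

\begin{definition}
A conductance rule of range $R$ assigns a number $c(b)\ge0$ to every pair $b=\{x,y\}$ of distinct vertices, in every graph of maximum degree at most $d$, subject to the following conditions.
\begin{itemize}
\item The value $c(b)$ depends only on the isomorphism type of the $R$-neighborhood of $b$, with $b$ marked.
\item We have $c(b)\ge1$ if $b$ is an edge, and $c(b)=0$ if $x$ and $y$ are at distance greater than $R$.
\end{itemize}
\end{definition}

Write $G_c$ for the resulting network on $V$, and put $\kappa=\sum_{y\ne o}c(\{o,y\})$. The graph $G^R$ is the case where $c(b)=1$ for all pairs at distance at most $R$. For $f\colon V\to\mathbb{R}$, define
\[
\En(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2,\qquad
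\En_c(f)=\sum_{b=\{x,y\}}c(b)(f(x)-f(y))^2 .
\]
Then $\En\le\En_c$, and $\En_c$ is at most a constant multiple of $\En$.

Orient all edges and pairs arbitrarily, and let $\chi_e$ be the standard basis of $\ell^2(E)$. Let $\D\subseteq\ell^2(E)$ be the space of gradients $\nabla f$ with $\En(f)<\infty$. It is the orthogonal complement of the finite cycles. It splits as $\D=\D_0\oplus\Ha$, where $\D_0$ is the closure of the gradients of finitely supported functions and $\Ha$ consists of gradients of harmonic functions. Let $P$ and $P_0$ be the orthogonal projections onto $\D$ and $\D_0$. For a bounded operator $A$ on $\ell^2(E)$, put
\[
\Tr A=\frac12\sum_{e\ni o}\langle A\chi_e,\chi_e\rangle .
\]

We use the following standard facts; see also \cite[Chapter 10]{LP}. Part (3) includes Trofimov's theorem on transitive graphs of polynomial growth \cite{Tro}.

\begin{theorem}[Benjamini--Lyons--Peres--Schramm \cite{BLPS}]\label{thm:blps}
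For a transitive graph $G$, the following hold.
\begin{enumerate}
\item The wired forest has expected degree $2$. Equivalently, $\Tr P_0=1$.
\item The free and wired forests have the same law if and only if $\D=\D_0$. This holds whenever $G$ is amenable.
\item Almost surely, the wired forest is connected if balls of radius $j$ have $O(j^4)$ vertices, and has infinitely many trees otherwise.
\item For distinct pairs $b_1,\dots,b_m$, we have
\[
\mathbb{P}[b_1,\dots,b_m\in\F(G_c)]=\det\big(Y(b_i,b_j)\big),
\]
where $Y$ is the orthogonal projection onto the space of vectors $\big(\sqrt{c(b)}\,(f(y)-f(x))\big)_{b=(x,y)}$ with $\En_c(f)<\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hutchcroft--Nachmias \cite{HN}; see also Tim\'ar \cite{Tim}]\label{thm:dichotomy}
On a unimodular transitive network, the free forest is either almost surely connected or almost surely has infinitely many trees.
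\end{theorem}

Set
\[
r=\Tr P,\qquad \beta=r-1,\qquad p=\max_{e\ni o}\langle P\chi_e,\chi_e\rangle\in(0,1].
\]
The number $\beta$ is the trace of the projection onto $\Ha$. For a Cayley graph it is the first $\ell^2$-Betti number of the group.

Let $M$ be the bounded self-adjoint operator on $\D$ defined by
\[
\langle M\nabla f,\nabla f\rangle=\En_c(f),
\]
and extend it by the identity on $\D^\perp$. Then $M\ge I$, and $\Tr\log M$ is the logarithm of its Fuglede--Kadison determinant. The following bound is our main tool.

\begin{theorem}\label{thm:bound}
If $\F(G_c)$ is almost surely connected, then
\[
\Tr\log M\le r\left(1+\log\frac{\kappa p}{2r}\right).
\]
\end{theorem}

\section{Finite models}\label{sec:models}

In this section and the next, we assume that $\F(G_c)$ is almost surely connected. We first use this assumption to approximate $G$ by finite graphs. The following theorem builds on work of Bowen and of Elek.

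\begin{theorem}[Elek--Lippner \cite{EL}, Benjamini--Lyons--Schramm \cite{BLS}]\label{thm:sofic}
Every unimodular random rooted tree of bounded degree, with vertex and edge marks in a countable set, is a local weak limit of finite marked graphs.
\end{theorem}

It has a well-known consequence, whose proof we recall.

\begin{lemma}\label{lem:sofic}
There are finite graphs $X_i$ of maximum degree at most $d$ that converge locally to $G$.
\end{lemma}

\begin{proof}
Color the edges of the tree $\F(G_c)$ properly with finitely many colors, greedily in the order given by independent uniform labels. Each $G$-neighbor of a vertex $x$ is specified by the word of colors along the tree path from $x$ to it. Mark $x$ with these $d$ words. The marked tree is invariant under the automorphisms of $G$, so it is unimodular.

Take finite marked graphs as in Theorem \ref{thm:sofic}. Join two distinct vertices if each is reached from the other by following, unambiguously, a word in its mark. All degrees are then at most $d$. Every ball of $G$ about $o$ is almost surely determined in this way by a finite ball of the marked tree. So the new graphs converge locally to $G$.
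\end{proof}

Now let $X$ be a finite graph on $n$ vertices with maximum degree at most $d$, and let $L\ge 2R$. Let $W\subseteq\mathbb{R}^{E(X)}$ be the orthogonal complement of the cycles of length at most $L$. Let $P_L$ be the orthogonal projection onto $W$, and put $k=\dim W$. Note that $P_L$ annihilates every closed walk of length at most $L$.

For a pair $b=(x,y)$ with $c(b)>0$, let $\gamma_b$ be the average of the signed indicator vectors of the geodesics from $x$ to $y$. Set
\[
v_b=P_L\gamma_b .
\]
Since $L\ge2R$, the vector $v_b$ is also the projection of any one of these geodesics. We have $\|v_b\|\le R$, and the vectors $v_e$ for $e\in E(X)$ span $W$.

Define the operator $M_X=\sum_b c(b)\,v_bv_b^{\top}$ on $W$. The edges alone contribute at least the identity, so $M_X\ge I$. For a set $S$ of $k$ pairs, let $c(S)=\prod_{b\in S}c(b)$, and let $\det v_S$ be the determinant of $(v_b)_{b\in S}$ in an orthonormal basis of $W$. The Cauchy--Binet formula says that
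\begin{equation}\label{eq:mu}
\mu(S)=\frac{c(S)\,(\det v_S)^2}{\det M_X}
\end{equation}
is a probability measure. It is determinantal \cite{Lyo}, with kernel
\[
Y_X(b,b')=\sqrt{c(b)c(b')}\,\langle M_X^{-1}v_b,v_{b'}\rangle .
\]

The next lemma says that $\mu$ approximates the forest. Its proof uses L\"uck's integrality argument \cite{Luc}. Lyons and Thom \cite{LT} also study the free forest through finite determinantal approximations.

\begin{lemma}\label{lem:model}
For every $\epsilon>0$, we can choose $X$ and $L$ so that the following hold.
\begin{enumerate}
\item We have $n\ge1/\epsilon$, $|k/n-r|\le\epsilon$, and $\sum_b c(b)\le(\kappa/2+\epsilon)n$.
\item We have $\log\det M_X\ge(\Tr\log M-\epsilon)n$.
\item All but at most $\epsilon n$ edges $e$ satisfy $\|v_e\|^2\le p+\epsilon$.
\item With probability at least $1/2$ over $S\sim\mu$, for all but at most $\epsilon n$ edges $e$, the vector $v_e$ is an integer combination of the vectors $v_b$ with $b\in S$.
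\end{enumerate}
\end{lemma}

\begin{proof}
Take the graphs $X_i$ of Lemma \ref{lem:sofic}, with $n_i$ vertices. Since $G$ is infinite, $n_i\to\infty$. We first let $i\to\infty$ with $L$ fixed, and then let $L\to\infty$.

Define $P_L$ and $\gamma_b$ on $G$ exactly as on a finite graph. On any of these graphs, let $J$ be the matrix with rows $\sqrt{c(b)}\,\gamma_b$. Its norm is bounded in terms of $d$ and $c$, and $J^{\top}J\ge I$. Put
\[
M_L=P_LJ^{\top}JP_L+I-P_L,
\]
and consider the three matrices
\begin{equation}\label{eq:three}
P_L,\qquad \log M_L,\qquad JP_LM_L^{-1}P_LJ^{\top}.
\end{equation}
On a finite graph $X$, the first two have traces $k$ and $\log\det M_X$, and the third is $Y_X$.

We claim that for fixed $L$, $t$, and $\delta>0$, all but $o(n_i)$ vertices of $X_i$ have a $t$-ball isomorphic to that of $G$, in such a way that corresponding entries of the matrices \eqref{eq:three} differ by at most $\delta$.

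Let $K=\sum_z zz^{\top}$, where $z$ runs over the signed indicator vectors of the cycles of length at most $L$. This is a positive semidefinite integer matrix, and $P_L$ projects onto its kernel. Its norm is at most some $\Lambda=\Lambda(d,L)\ge2$. On $X_i$, the product of its nonzero eigenvalues is a positive integer. Hence for $0<\eta<1$, at most $dn_i\log\Lambda/\log(1/\eta)$ eigenvalues lie in $(0,\eta]$. It follows that the contractions $Q_j=(I-K/\Lambda)^j$ satisfy
\[
\lim_{j\to\infty}\ \sup_i\ \frac1{n_i}\|Q_j-P_L\|_{\mathrm{HS}}^2=0 .
\]
On $G$, we have $Q_j\to P_L$ strongly.

The spectrum of $M_L$ lies in a fixed compact subinterval of $[1,\infty)$. So each matrix in \eqref{eq:three} can be approximated in operator norm by a polynomial in $P_L$, $J$, and $J^{\top}$, with the same polynomial on every graph. Replace $P_L$ by $Q_j$ in this polynomial. For large $j$, the squared Hilbert--Schmidt norm of the change on $X_i$ is an arbitrarily small multiple of $n_i$. So the entries change little in the $t$-balls of all but an arbitrarily small fraction of the vertices. On $G$, the entries in a $t$-ball change little by strong convergence. After the replacement, each entry is determined by a ball of bounded radius. The claim now follows from local convergence.

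Next, $P_L\to P$ strongly on $G$ as $L\to\infty$. Since $\|J\nabla f\|^2=\En_c(f)$, the matrices \eqref{eq:three} converge strongly to $P$, $\log M$, and $JPM^{-1}PJ^{\top}$. The last of these is the orthogonal projection onto $J\D$, which is the kernel $Y$ of Theorem \ref{thm:blps}.

The diagonal entries, together with local convergence, now give (1), (2), and (3) for all large $L$ and then all large $i$.

For (4), call an edge \emph{$\ell$-bad} for a set of pairs if its endpoints are not joined by a path of at most $\ell$ of those pairs. Since $\F(G_c)$ is connected, we can choose $\ell$ so that each edge of $G$ is $\ell$-bad for the forest with probability at most $\epsilon/(2d)$. This probability is a polynomial in the entries of $Y$ within a ball of bounded radius. So for large $L\ge\ell R+1$ and then large $i$, the expected number of $\ell$-bad edges for $S\sim\mu$ is at most $\epsilon n_i/2$. By Markov's inequality, with probability at least $1/2$ there are at most $\epsilon n_i$ of them.

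If $e$ is not $\ell$-bad, replace each pair on its connecting path by a geodesic. Together with $e$ this gives a closed walk of length at most $L$. Applying $P_L$ writes $v_e$ as a signed sum of vectors $v_b$ with $b\in S$.
\end{proof}

\section{Counting bases}\label{sec:count}

Here we prove the determinant bound. Fix $\epsilon$, $X$, and $L$ as in Lemma \ref{lem:model}. Call $S$ \emph{good} if $\mu(S)>0$ and $S$ has the property in part (4). Good sets have small determinants.

\begin{lemma}\label{lem:small}
If $S$ is good, then $(\det v_S)^2\le(p+\epsilon)^k(R^2/p)^{2\epsilon n}$.
\end{lemma}

\begin{proof}
Discard the edges that are exceptional in (3) or (4). There are at most $2\epsilon n$ of them. Since the vectors $v_e$ span $W$, the remaining edges contain a set $C$ of size at least $k-2\epsilon n$ whose vectors are linearly independent.

Express these vectors in the basis $(v_b)_{b\in S}$. The coefficients form an integer matrix of full row rank $|C|$. Choose a nonzero maximal minor $m$, and let $S'\subseteq S$ index the columns it does not use. Then $|S'|\le2\epsilon n$, and
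\[
\det(v_C,v_{S'})=\pm m\det v_S .
\]
Since $m$ is a nonzero integer, Hadamard's inequality gives
\[
(\det v_S)^2\le(p+\epsilon)^{|C|}R^{2|S'|}\le(p+\epsilon)^k(R^2/p)^{2\epsilon n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Good sets have total probability at least $1/2$. By \eqref{eq:mu} and Lemma \ref{lem:small},
\begin{align*}
\frac12\det M_X&\le(p+\epsilon)^k(R^2/p)^{2\epsilon n}\sum_{|S|=k}c(S)\\
&\le(p+\epsilon)^k(R^2/p)^{2\epsilon n}\,\frac{\big(\sum_bc(b)\big)^k}{k!}.
\end{align*}
Take logarithms and use $\log k!\ge k\log k-k$. Parts (1) and (2) of Lemma \ref{lem:model} give
\[
\Tr\log M-2\epsilon\le\frac kn\left(1+\log\frac{(\kappa/2+\epsilon)(p+\epsilon)}{k/n}\right)+2\epsilon\log\frac{R^2}{p}.
\]
Now let $\epsilon\to0$, so that $k/n\to r$.
\end{proof}

\section{High powers}\label{sec:powers}

We show in this section that high powers violate Theorem \ref{thm:bound} whenever $\beta>0$. Write $\En_R$ and $M_R$ for $\En_c$ and $M$ in the case $G_c=G^R$. Let $B(x,j)$ be the ball of radius $j$ about $x$ in $G$, and let $\omega_j$ be its size. By transitivity, $\omega_{i+j}\le\omega_i\omega_j$.

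\begin{lemma}\label{lem:lower}
Let $a=1/(4d(d+1))$. Then $\En_R(f)\ge a\,\omega_R\,\En(f)$ for all $f$ and $R$.
\end{lemma}

\begin{proof}
For adjacent $x,y$ and $z\in B(x,R-1)$, we have
\[
(f(x)-f(y))^2\le2(f(x)-f(z))^2+2(f(y)-f(z))^2 .
\]
Summing over all such ordered triples gives $2\omega_{R-1}\En(f)\le8d\,\En_R(f)$. Finally, $\omega_R\le(d+1)\omega_{R-1}$.
\end{proof}

In the limit, energy of this order is possible only in $\D_0$.

\begin{lemma}\label{lem:limit}
Suppose that $G$ is nonamenable, and fix $K>0$. Along a sequence $R\to\infty$, let $f_R$ satisfy $\En(f_R)\le1$ and $\En_R(f_R)\le K\omega_R$. If $\nabla f_R$ converges weakly to $\theta$, then $\theta\in\D_0$.
\end{lemma}

\begin{proof}
Normalize so that $f_R(o)=0$. Then $f_R$ converges pointwise to a function $f$ with $\nabla f=\theta$. We will show that $f$ has a limit at infinity.

By nonamenability, there is $\lambda>1$ with $\omega_{j+1}\ge\lambda\omega_j$ for all $j$. Let $m_j(x)$ be the average of $f_R$ over $B(x,j)$, and put
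\[
g_R=\frac1R\sum_{j=0}^{R-1}m_j .
\]

First we check that $g_R$ is nearly constant on bounded sets. Let $x$ and $y$ be adjacent, and let $i+j=R-1$. If $w$ is at distance $i$ from $x$, then $B(w,R)$ contains both $B(x,j)$ and $B(y,j)$. Comparing each average with $f_R(w)$ gives
\[
\omega_j\,(m_j(x)-m_j(y))^2\le4\sum_{z\in B(w,R)}(f_R(w)-f_R(z))^2 .
\]
There are at least $(1-1/\lambda)\omega_i$ such vertices $w$, and $\omega_i\omega_j\ge\omega_R/(d+1)$. Sum over $w$ and then over $j$. Different values of $j$ involve disjoint spheres, so
\[
\frac{1-1/\lambda}{d+1}\,\omega_R\sum_{j=0}^{R-1}(m_j(x)-m_j(y))^2\le8\,\En_R(f_R)\le8K\omega_R .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flat}
g_R(x)-g_R(y)=O(R^{-1/2}).
\end{equation}

Next we compare $g_R$ with $f_R$. Fix $x$ and a breadth-first spanning tree rooted at $x$. Let $\phi$ be the average of the tree paths from $x$ to the vertices of $B(x,j)$, so that
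\[
m_j(x)-f_R(x)=\langle\nabla f_R,\phi\rangle .
\]
For $1\le t\le j$, each tree edge between levels $t-1$ and $t$ carries flow at most $\omega_{j-t}/\omega_j\le\lambda^{-t}$. Together these edges carry flow at most $1$, so they contribute at most $\lambda^{-t}$ to $\|\phi\|^2$. Split the inner product at level $t$ and average over $j$. For every $t\ge1$, this gives
\begin{equation}\label{eq:close}
|g_R(x)-f_R(x)|\le(\lambda-1)^{-1/2}\left(\big\|\nabla f_R|_{B(x,t)}\big\|+\lambda^{-t/2}\right),
\end{equation}
where the gradient is restricted to the edges inside the ball.

In particular, $g_R(o)$ is bounded. Pass to a subsequence along which it converges, say to $\alpha$. By \eqref{eq:flat}, $g_R(x)\to\alpha$ for every $x$. So \eqref{eq:close} gives
\[
|\alpha-f(x)|\le(\lambda-1)^{-1/2}\left(\big\|\theta|_{B(x,t)}\big\|+\lambda^{-t/2}\right).
\]
Since $\theta$ is square summable and $t$ is arbitrary, $f(x)\to\alpha$ as $x\to\infty$.

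For $\delta>0$, the function $(f-\alpha-\delta)_+-(\alpha-f-\delta)_+$ therefore has finite support. As $\delta\to0$, its gradient converges to $\theta$ in $\ell^2(E)$ by dominated convergence. Hence $\theta\in\D_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\beta=0$, so that $\D=\D_0$. The energies $\En$ and $\En_R$ are comparable, so the same equality holds for $G^R$. The result then follows from parts (2) and (3) of Theorem \ref{thm:blps}. This case includes all amenable graphs, and so all graphs of at most quartic growth.

Now suppose that $\beta>0$. Then $G$ is nonamenable. Fix $K>a$. Let $q_R$ be the spectral projection of $M_R|_{\D}$ for the interval $[0,K\omega_R]$, extended by zero on $\D^\perp$.

Let $q$ be a weak operator limit of a subsequence of the $q_R$. For each unit vector $\theta$, Lemma \ref{lem:limit} applies to the gradients $q_R\theta$ and shows that $q\theta\in\D_0$. So $q$ is a positive contraction with range in $\D_0$, and hence $q\le P_0$. The trace is a finite sum of matrix entries, so weak compactness gives
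\[
\limsup_{R\to\infty}\Tr q_R\le\Tr P_0=1 .
\]
By Lemma \ref{lem:lower},
\[
\log M_R\ge\log(a\omega_R)\,P+\log(K/a)\,(P-q_R).
\]
Taking traces,
\[
\liminf_{R\to\infty}\big(\Tr\log M_R-r\log\omega_R\big)\ge r\log a+\beta\log(K/a).
\]
Since $K$ is arbitrary, $\Tr\log M_R-r\log\omega_R\to\infty$.

If $\F(G^R)$ is almost surely connected, then Theorem \ref{thm:bound}, with $\kappa\le\omega_R$ and $p\le1\le r$, bounds this quantity by $r$. That can happen for only finitely many $R$. For every other $R$, there are infinitely many trees by Theorem \ref{thm:dichotomy}.
\end{proof}

\section{Regular trees and random walks}\label{sec:trees}

The preceding argument does not say how large $R$ must be. In this section we obtain explicit bounds in two cases where $M$ can be diagonalized.

Let $\Delta$ and $\Delta_c$ be the Laplacians of $G$ and $G_c$. For an operator $A$ on $\ell^2(V)$, write $\tau(A)=\langle A\delta_o,\delta_o\rangle$. The quantity $\tau(\log\Delta)$ is Lyons's tree entropy \cite{LyoT}.

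\begin{lemma}\label{lem:split}
Suppose that $\beta>0$ and that $\Delta_c$ is a polynomial in $\Delta$. Suppose also that $\En_c(h)=\sigma\En(h)$ for every harmonic function $h$ of finite energy. Then
\[
\Tr\log M=\beta\log\sigma+\tau(\log\Delta_c)-\tau(\log\Delta).
\]
\end{lemma}

\begin{proof}
Both Laplacians annihilate constant functions, so the polynomial has no constant term. Thus $\Delta h=0$ implies $\Delta_ch=0$. For such $h$ of finite energy and finitely supported $f$, we get
\[
\langle M\nabla f,\nabla h\rangle=\langle f,\Delta_ch\rangle=0 .
\]
So $M$ preserves $\D_0$ and $\Ha$, and the contribution of $\Ha$ is $\beta\log\sigma$.

Since $G$ is nonamenable, $\Delta$ is invertible on $\ell^2(V)$. The map $U=\nabla\Delta^{-1/2}$ is unitary onto $\D_0$, and $U^*MU=\Delta^{-1}\Delta_c$. For an automorphism-invariant operator $A\ge0$, apply the mass transport principle to the squared entries of $UA^{1/2}$. This gives $\Tr(UAU^*)=\tau(A)$. Now take $A=\log(\Delta^{-1}\Delta_c)$.
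\end{proof}

The connected case of Theorem \ref{thm:tree} holds in every degree.

\begin{lemma}\label{lem:square}
For every $d\ge3$, the forest $\F(\T_d^2)$ is almost surely connected.
\end{lemma}

\begin{proof}
Let $T$ be a finite subtree of $\T_d$, and let $xy$ be an edge of $T$. Let $H_{xy}$ be the subgraph of $T^2$ induced by $x$ and the component of $T-xy$ containing $y$. Only $x$ and $y$ can have neighbors outside $H_{xy}$. For $m\ge1$, consider the probability that the path from $x$ to $y$ in a uniform spanning tree of $H_{xy}$ visits a vertex at $T$-distance greater than $m$ from $y$. Let $t_m$ be its supremum over $T$, $x$, and $y$.

The vertex $x$ has degree at most $d$ in $H_{xy}$. By Kirchhoff's formula, the path is the single edge $xy$ with probability at least $1/d$. Otherwise its last edge lies in $H_{yz}$ for exactly one $T$-neighbor $z\ne x$ of $y$.

For a given $z$, this happens precisely when the spanning tree restricts to a spanning tree of $H_{yz}$ and its other edges contain a path from $x$ to $z$. Conditioned on this event, the restriction to $H_{yz}$ is uniform. The path from $x$ to $z$ avoids $y$. It therefore stays among the $T$-neighbors of $y$, since a visit deeper into some $H_{yz'}$ would have to use both $y$ and $z'$. Hence
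\[
t_{m+1}\le(1-1/d)\,t_m .
\]

In a uniform spanning tree of $T^2$, the path from $x$ to $y$ lies in $H_{xy}$ or in $H_{yx}$. Conditioned on either event, the restriction to that subgraph is a uniform spanning tree. So with probability at least $1-2t_m$, the path stays within $T$-distance $m$ of $\{x,y\}$. This bound passes to the weak limit as $T$ exhausts $\T_d$. Since $t_m\to0$, the endpoints of each edge of $\T_d$ are almost surely joined in $\F(\T_d^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
The case $R=1$ is trivial, and $R=2$ is Lemma \ref{lem:square}. Let $R\ge3$, and put $q=d-1\ge16$ and $N=1+q+\dots+q^{R-1}$. A tree has no cycles, so
\[
p=1,\qquad r=d/2,\qquad \beta=(q-1)/2,\qquad \kappa=dN .
\]
The distance matrices of a regular tree are polynomials in its adjacency matrix, so $\Delta_c$ is a polynomial in $\Delta$.

Let $\theta=\nabla h\in\Ha$, viewed as an antisymmetric function on directed edges. The sum of $\theta$ over the $q$ nonbacktracking continuations of a directed edge $e$ equals $\theta(e)$. Summing over nonbacktracking paths $(e_1,\dots,e_m)$ therefore gives
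\[
\sum\theta(e_i)\theta(e_j)=2q^{m-1-|i-j|}\,\En(h).
\]
So Lemma \ref{lem:split} applies, with
\[
\sigma=\sum_{m=1}^Rq^{m-1}\sum_{i,j=1}^mq^{-|i-j|}.
\]
The inner sum increases with $m$, so the weighted average $\sigma/N$ increases with $R$. Evaluating at $R=3$, we have
\[
\frac{\sigma}{N}\ge\frac{3q^2+6q+5}{q^2+q+1}\ge\frac{3(q+2)}{q+1},
\qquad\text{so}\qquad
\log\frac\sigma N\ge\log3+\frac1{q+2}.
\]

Jensen's inequality gives $\tau(\log\Delta)\le\log d$. The spectral measure of $\Delta_c$ at $o$ has mean $\kappa$ and variance $\kappa$. It is supported on $s\ge9$, because $\Delta_c\ge\Delta\ge(\sqrt q-1)^2$ by Kesten's formula for the spectral radius of a tree \cite{Kes}. Integrating
\[
\log\frac s\kappa\ge1-\frac\kappa s=\frac{s-\kappa}{\kappa}-\frac{(s-\kappa)^2}{\kappa s}
\]
gives $\tau(\log\Delta_c)\ge\log\kappa-1/9$. Thus
\[
\Tr\log M\ge\beta\log\sigma+\log N-\frac19 .
\]

If the forest were almost surely connected, Theorem \ref{thm:bound} would give $\Tr\log M\le(1+\beta)(1+\log N)$. It would follow that
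\[
\frac{q-1}{2}\left(\log3-1+\frac1{q+2}\right)\le\frac{10}{9}.
\]
But the left side increases with $q$, and it exceeds $1.15$ at $q=16$. So there are infinitely many trees, by Theorem \ref{thm:dichotomy}.
\end{proof}

For the conductances of the $R$-step random walk, we get a threshold that depends only on $\beta$.

\begin{theorem}\label{thm:walk}
Let $G$ be a unimodular transitive graph that is also edge-transitive, with $\beta>0$. Let $R>\exp(1+1/\beta)$ be odd, and let $c(\{x,y\})$ be the number of walks of length $R$ from $x$ to $y$. Then $\F(G_c)$ almost surely has infinitely many trees. In particular, $R=3$ suffices if $\beta\ge11$.
\end{theorem}

\begin{proof}
Since $R$ is odd, $c$ is a conductance rule. We have $\kappa\le d^R$, and edge-transitivity gives $p=2r/d$. Let $\Pi$ be the transition operator of simple random walk. Then $\Delta=d(I-\Pi)$ and $\Delta_c=d^R(I-\Pi^R)$.

A harmonic function has orthogonal increments along the walk, and counting measure is stationary. So Lemma \ref{lem:split} applies with $\sigma=Rd^{R-1}$, and
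\[
\Tr\log M=r\log d^{R-1}+\beta\log R+\tau\big(\log(I+\Pi+\dots+\Pi^{R-1})\big).
\]
For odd $R\ge3$ and $|s|\le1$, we have $1+s+\dots+s^{R-1}\ge\exp(s)$. Indeed, the left side is at least $1+s+s^2$ if $s\ge0$, and at least $1/(1-s)$ if $s\le0$. So the last term in the display is at least $\tau(\Pi)=0$.

If the forest were almost surely connected, Theorem \ref{thm:bound} would give $\beta\log R\le1+\beta$, contrary to the choice of $R$. Theorem \ref{thm:dichotomy} completes the proof.
\end{proof}

\section{Questions}\label{sec:questions}

Our results leave several natural questions open.

\begin{itemize}
\item {\bf What happens on trees of small degree?} For $3\le d\le16$, the forest $\F(\T_d^R)$ is connected for $R\le2$ and disconnected for large $R$. We do not know whether $\F(\T_3^3)$ is connected.

\item {\bf Is there a single transition?} If $\F(G^R)$ is disconnected, must $\F(G^{R+1})$ be disconnected too? Theorem \ref{thm:tree} shows that this holds for regular trees of degree at least $17$.

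\item {\bf Is unimodularity needed?} Lemmas \ref{lem:lower} and \ref{lem:limit} hold for all transitive graphs. A nonunimodular graph is not a local limit of finite graphs, however, so our proof of Theorem \ref{thm:bound} does not apply to it.
\end{itemize}

\end{document}
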